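\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Iloc}{\mathcal I_{\mathrm{loc}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supn}[1]{\sup_{#1}\!{}^{+}\,}

\begin{document}
\title[Spherical averages on semisimple Lie groups]{Sharp noncommutative ergodic theorems for spherical averages on semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected noncompact semisimple Lie group with finite center, let $K$ be a maximal compact subgroup, and let $n=\dim G/K$. We consider the averages $(\sigma_t)_{t>0}$ over the geodesic spheres of $G/K$, for a trace-preserving action of $G$ on a semifinite von Neumann algebra. We prove that the noncommutative maximal inequality and the pointwise ergodic theorem hold in $L_p$ for every $p>n/(n-1)$, and that this range is optimal for every $G$. There is no restriction on the rank, the case $n=2$ is included, and no spectral gap is assumed. At $p=n/(n-1)$ we prove a restricted weak type inequality for $n\geq3$; it fails for $n=2$. A spectral gap gives exponential convergence with no loss of integrability. The main ingredient is a decay estimate for the spherical transform of $\sigma_t$ which is uniform over the whole unitary spectrum in arbitrary rank.
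\end{abstract}
\maketitle

\section{Introduction}

Pointwise ergodic theorems are usually obtained from maximal inequalities, and for singular averages the range of such an inequality is governed by curvature. The model case is that of spheres in $\R^n$. Their maximal operator is bounded on $L_p$ exactly when $p>n/(n-1)$, by Stein \cite{Ste76} for $n\geq 3$ and by Bourgain \cite{Bou86} for $n=2$. At the critical exponent it is of restricted weak type if $n\geq3$ \cite{Bou85}, but not if $n=2$ \cite{STW03}.

For a semisimple Lie group $G$ one averages over the geodesic spheres of the symmetric space $G/K$. Since $G$ is not amenable, estimates for large radii cannot be transferred from $G/K$ to a general action. Nevo \cite{Nev94,Nev97} and Nevo--Stein \cite{NS97} used spectral theory to treat measure-preserving actions of simple groups of real rank one, for $n=\dim G/K>2$ and $p>n/(n-1)$. Cowling and Nevo \cite{CN01} obtained results for spheres on complex groups. For general semisimple groups, Margulis, Nevo and Stein \cite{MNS00} treated balls, shells and spheres of integer radius in the presence of a spectral gap. We refer to \cite{Nev06} for a survey. For the maximal operator on the space $G/K$ itself in rank one, including the hyperbolic plane, see Ionescu \cite{Ion00} and the recent paper \cite{DP26}.

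The noncommutative theory rests on the maximal ergodic theorems of Yeadon \cite{Yea77} and Junge--Xu \cite{JX07}. It was extended to groups of polynomial growth in \cite{HLW21}, and to Euclidean spheres by Hong \cite{Hon20}. Hong, Lai and Wang \cite{HLW25} proved the operator-valued circular maximal theorem by means of a local smoothing estimate, which Lai and Liu \cite{LL26b} have sharpened. Lai and Liu \cite{LL26a} also obtained maximal inequalities for small radii over variable hypersurfaces in dimension $n\geq3$.

The work closest to ours is that of Hong and Ray \cite{HR25}. Their main theorem is the maximal inequality over the spheres of radius $t\geq 1$ for actions of $SO^0(n,1)$ on a finite von Neumann algebra, with $n>2$ and $p>n/(n-1)$. They indicate that the method extends to other groups of rank one. In higher rank they assume a spectral gap, and treat spheres of integer radius as well as regular families such as balls.

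In this article we determine the exact range for all semisimple groups and all radii. Throughout, $G$ is a connected noncompact semisimple Lie group with finite center, $K$ is a maximal compact subgroup, and $X=G/K$ carries a $G$-invariant Riemannian metric. We put
\[
n=\dim X\geq 2,\qquad p_n=\frac n{n-1}.
\]
Let $\sigma_t$ and $\beta_t$ be the bi-$K$-invariant probability measures on $G$ which project to the normalized Riemannian measures of the sphere and the ball of radius $t$ about $o=eK$. Let $(\M,\tau,G,\pi)$ be a $W^*$-dynamical system with $\tau$ semifinite, and let $P$ be the projection onto the $G$-invariant elements. Thus $Px=\tau(x)1$ when $\tau(1)=1$ and the action is ergodic. The remaining notation is explained in Section~\ref{sec:prelim}.

\begin{thm}[Spherical averages]\label{thm:main}
Let $p_n<p<\infty$ and $x\in L_p(\M)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With a constant independent of the dynamical system,
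\[
\Big\|\supn{t>0}\pi(\sigma_t)x\Big\|_p\leq C_p\|x\|_p .
\]
\item $\pi(\sigma_t)x\to Px$ b.a.u.\ as $t\to\infty$. The convergence is a.u.\ if $p>2$.
\item If the action has a spectral gap, there are $\varepsilon,C>0$, depending also on the gap but not on $x$, such that
\[
\Big\|\supn{t\geq1}e^{\varepsilon t}\big(\pi(\sigma_t)x-Px\big)\Big\|_p\leq C\|x\|_p ,
\]
and $e^{\varepsilon t}(\pi(\sigma_t)x-Px)\to0$ a.u.\ as $t\to\infty$.
\end{enumerate}
\end{thm}

The next theorem shows that the range is optimal and describes the endpoint.

\begin{thm}[The critical exponent]\label{thm:end}
Let $p=p_n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $n\geq3$. For every $x\in L_{p,1}(\M)$ and $\lambda>0$ there is a projection $e\in\M$ with
\[
\sup_{t>0}\|e(\pi(\sigma_t)x)e\|_\infty\leq\lambda,\qquad \tau(e^\perp)\leq C\lambda^{-p}\|x\|_{p,1}^p .
\]
Moreover $\pi(\sigma_t)x\to Px$ b.a.u.\ as $t\to\infty$.
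\item Every $G$ has an ergodic action on a probability space with a function $f\geq0$ which lies in $L_{p,r}$ for all $r>1$ and satisfies $\limsup_{t\to\infty}\pi(\sigma_t)f=\infty$ a.e. In particular, parts \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:main} fail for every exponent in $[1,p_n]$.
\item If $n=2$, the inequality in \textup{(i)} fails for the same action.
\end{enumerate}
\end{thm}

Along the way we remove the spectral gap from the ergodic theorem for balls.

\begin{thm}[Ball averages]\label{thm:ball}
All assertions of Theorem~\ref{thm:main} hold for $\beta_t$ in place of $\sigma_t$, for every $1<p<\infty$.
\end{thm}

The exponential estimate for balls in \cite{HR25} maps $L_p$ to $L_r$ with $r<p$, whereas here the exponent is preserved. Theorem~\ref{thm:ball} does not extend to $p=1$ in general, by an example of Bowen and Burton \cite{BB19}. We do not decide whether the convergence is a.u., rather than only b.a.u., when $p\leq2$ and there is no gap.

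We know of no earlier proof of Theorem~\ref{thm:main} for general groups of higher rank, even when $\M$ is commutative. Taking $\M=L_\infty(G)$, it contains the spherical maximal theorem on every symmetric space of noncompact type.

The main new ingredient is Theorem~\ref{thm:decay}. It gives the Euclidean rate of decay for the spherical transform of $\sigma_t$, uniformly over all positive definite spherical functions. In higher rank this transform is not a function of the Laplace eigenvalue, and the spectral parameter may be singular or nontempered. We therefore make no use of asymptotic expansions. In normal coordinates a spherical function solves a Euclidean Schr\"odinger equation, which we treat as a perturbed oscillator in negative Sobolev spaces of the unit sphere. The rest of the proof uses the classical Littlewood--Paley approach to spherical maximal functions and Bourgain's endpoint argument \cite{Bou85}. For $n=2$ we also use the local smoothing estimate of \cite{HLW25}, in the manner of \cite{MSS92}. No result of \cite{HR25} is needed.

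The paper is organized as follows. Section~\ref{sec:prelim} contains the preliminaries, and Section~\ref{sec:ball} the maximal inequality for balls. Section~\ref{sec:spec} proves the spectral estimate, and Section~\ref{sec:l2} derives the $L_2$-bounds. Section~\ref{sec:two} deals with the hyperbolic plane. Theorems~\ref{thm:main} and~\ref{thm:ball} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:end} in Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants which may change from line to line. Unless stated otherwise they do not depend on the dynamical system.

\subsection{Noncommutative vector-valued $L_p$-spaces and pointwise convergence}
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. The Lorentz space $L_{p,1}(\M)$ is normed by $\|x\|_{p,1}=\int_0^\infty\tau(\chi_{(s,\infty)}(|x|))^{1/p}\,ds$.

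The norm $\|\sup_t^+x_t\|_p$ of the Banach space $L_p(\M;\ell_\infty)$ is the infimum of $\|a\|_{2p}\sup_t\|y_t\|_\infty\|b\|_{2p}$ over all factorizations $x_t=ay_tb$. It is the supremum of the norms of the finite subfamilies, and these spaces form a complex interpolation scale for $1\leq p\leq\infty$ \cite[Section 2]{JX07}. For self-adjoint $x_t$ the norm equals $\inf\{\|a\|_p:-a\leq x_t\leq a\text{ for all }t\}$. For countably many index sets $I$ and $p<\infty$ we have
\begin{equation}\label{eq:union}
\Big\|\supn{I,\,t\in I}x_{I,t}\Big\|_p\leq2\Big(\sum_I\Big\|\supn{t\in I}x_{I,t}\Big\|_p^p\Big)^{1/p}.
\end{equation}
Indeed, pass to real and imaginary parts, and note that $a_I\leq(\sum_{I'}a_{I'}^p)^{1/p}$ for positive $a_I$ by operator monotonicity.

We say that $x_t\to0$ \emph{bilaterally almost uniformly} (b.a.u.) if for each $\delta>0$ there is a projection $e$ with $\tau(e^\perp)<\delta$ and $\|ex_te\|_\infty\to0$. If one can arrange $\|x_te\|_\infty\to0$, the convergence is \emph{almost uniform} (a.u.).

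A family of linear maps $T_t$ from a Banach space to the $\tau$-measurable operators is of \emph{weak type $p$} if for all $x$ and $\lambda>0$ there is a projection $e$ with
\[
\tau(e^\perp)\leq C\lambda^{-p}\|x\|^p,\qquad \sup_t\|e(T_tx)e\|_\infty\leq\lambda .
\]
It is of \emph{one-sided weak type $p$} if the same holds with $\|(T_tx)e\|_\infty$. A bound in $L_p(\M;\ell_\infty)$ implies weak type $p$ by Chebyshev's inequality. We shall use the usual \emph{Banach principle}: under weak type (respectively, one-sided weak type), the set of $x$ for which $T_tx\to0$ b.a.u.\ (respectively, a.u.) is closed. To see it, choose $x_j$ in this set with $\|x-x_j\|\leq4^{-j}$ and apply the hypothesis to $x-x_j$ with $\lambda=2^{-j}$. Then intersect, for large $j$, the resulting projections and those witnessing the convergence for $x_j$.

The following lemma is a version of Kolmogorov's chaining argument. Let $1\leq p<\infty$, let $I$ be a compact interval of length $\ell$, and let $F:I\to L_p(\M)$ be continuous. With $h_j=2^{-j}\ell$, put
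\[
s_0^p=\frac1\ell\int_I\|F(t)\|_p^p\,dt,\qquad
s_j^p=\frac{2^j}{\ell}\int_{I\cap(I-h_j)}\|F(t+h_j)-F(t)\|_p^p\,dt\quad(j\geq1),
\]
and $[F]_{p,I}=\big(\sum_{j\geq0}s_j^{1/2}\big)^2$.

\begin{lem}\label{lem:chain}
We have $\|\sup^+_{t\in I}F(t)\|_p\leq2[F]_{p,I}$. Moreover, for each $\lambda>0$ there is a projection $e$ with $\sup_{t\in I}\|F(t)e\|_\infty\leq\lambda$ and $\tau(e^\perp)\leq\lambda^{-p}[F]_{p,I}^p$.
\end{lem}

\begin{proof}
For a dyadic subinterval $Q$ of $I$, let $D_Q$ be the mean of $F$ on $Q$ minus its mean on the parent of $Q$. Let $D_I$ be the mean on $I$. If $Q$ and $Q+h_j$ are siblings, then
\[
D_Q=-D_{Q+h_j}=\frac1{2h_j}\int_Q(F(t)-F(t+h_j))\,dt .
\]
Hence $\sum_{|Q|=h_j}\|D_Q\|_p^p\leq s_j^p$ for all $j\geq0$. By continuity $F(t)=\sum_jD_{Q_j(t)}$ in $L_p$, where the $Q_j(t)$ are nested dyadic intervals containing $t$. So \eqref{eq:union} bounds the maximal norm by $2\sum_js_j\leq2[F]_{p,I}$.

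For the second assertion we may assume $0<[F]_{p,I}<\infty$. Put $\lambda_j=\lambda(s_j/[F]_{p,I})^{1/2}$, so that $\sum_j\lambda_j=\lambda$. Let $e$ be the infimum of the projections $\chi_{[0,\lambda_j]}(|D_Q|)$ over all $j$ and all $Q$ of length $h_j$. Then $\|F(t)e\|_\infty\leq\lambda$ and
\[
\tau(e^\perp)\leq\sum_{s_j\neq0}\lambda_j^{-p}s_j^p=\lambda^{-p}[F]_{p,I}^{p/2}\sum_js_j^{p/2}\leq\lambda^{-p}[F]_{p,I}^p.\qedhere
\]
\end{proof}

\subsection{Noncommutative dynamical systems}\label{sub:dyn}
A $W^*$-dynamical system is a pointwise weak$^*$ continuous action $\pi$ of $G$ on $\M$ by $\tau$-preserving $*$-automorphisms. It induces a strongly continuous isometric representation on $L_p(\M)$ for $p<\infty$. For a finite measure $\nu$ put $\pi(\nu)=\int\pi(g)\,d\nu(g)$. Then $\|\pi(\nu)\|_{p\to p}\leq\|\nu\|$, the total variation norm, for $1\leq p\leq\infty$. The bi-$K$-invariant measures form a commutative algebra whose unit is the Haar probability measure $m_K$ of $K$. We identify them with $K$-invariant measures on $X$.

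Put $T=\pi(\beta_1*\beta_1)$ and let $1<p<\infty$. By strict convexity, a fixed point of $T$ in $L_p(\M)$ is fixed by a neighborhood of the identity, hence by $G$. By the mean ergodic theorem, the Ces\`aro means of $T$ converge strongly to a contractive projection $P$ onto the $G$-invariant elements. For each integer $N\geq1$, the space $(1-T)^NL_p(\M)$ is dense in $\ker P$. We set
\[
\theta=1-\|\pi(\beta_1)-P\|_{2\to2}\in[0,1],
\]
and say that the action has a \emph{spectral gap} if $\theta>0$. This is automatic when $G$ has property (T).

\subsection{Structure theory for semisimple Lie groups}
A finite cover of $G$ is a product $G_0\times G_1\times\dots\times G_l$, where $G_0$ is compact and the other factors are noncompact and simple. All our averages factor through the trace-preserving conditional expectation onto the $G_0$-fixed subalgebra. We may therefore assume that $G=G_1\times\dots\times G_l$.

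Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Then $\mathfrak p=\bigoplus\mathfrak p_i$ is a Euclidean space of dimension $n$, and we write $Y=(Y_1,\dots,Y_l)$ for its elements. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, with positive roots $\alpha$ of multiplicity $m_\alpha$, and let $\rho=\frac12\sum m_\alpha\alpha=(\rho_1,\dots,\rho_l)$. In the normal coordinates $Y\mapsto\exp(Y)o$, the volume of $X$ is $J(Y)\,dY$. Here $J$ is $K$-invariant and
\[
J(H)=\prod_{\alpha>0}\Big(\frac{\sinh\alpha(H)}{\alpha(H)}\Big)^{m_\alpha},\qquad H\in\mathfrak a ;
\]
see \cite{Hel84}. Let $d\omega$ be the probability measure on the unit sphere $\Sp$ of $\mathfrak p$, and put $Z(t)=\int_\Sp J(t\omega)\,d\omega$. Then $\sigma_t$ is the image of $Z(t)^{-1}J(t\omega)\,d\omega$ under $\omega\mapsto\exp(t\omega)o$.

\begin{lem}\label{lem:geom}
\begin{enumerate}[label=\textup{(\roman*)}]
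\item We have $0\leq\partial_t\log J(t\omega)\leq2|\rho|$, and $\partial_t\log J(t\omega)\geq c$ for $t\geq1$. The same bounds hold for $\partial_t\log Z(t)$.
\item Every derivative of $\log J$ has at most polynomial growth on $\mathfrak p$.
\item There is $\eta>0$ such that $\sigma_t\{\exp(Y)o:\min_i|Y_i|\leq\eta t\}\leq Ce^{-ct}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may take $\omega$ in the closed positive chamber. For $a\geq0$, the function $\partial_t\log(\sinh(at)/at)$ takes values in $[0,a]$, increases in $a$ and in $t$, and is positive for $a,t>0$. It remains to note that $\sum m_\alpha\alpha(\omega)\leq2|\rho|$ and $\max_\alpha\alpha(\omega)\geq c$.

(ii) The matrix $\ad Y$ is symmetric for the Cartan inner product on $\mathfrak g$, and $\log J(Y)=\frac12\operatorname{tr}f(\ad Y)$ with $f(z)=\log(\sinh z/z)$. The function $f$ is holomorphic and $O(1+|z|)$ on $|\operatorname{Im}z|<2$. Write $f(\ad Y)$ as a Cauchy integral over a contour at distance $1$ from $[-\|\ad Y\|,\|\ad Y\|]$. On this contour each $Y$-derivative of $(z-\ad Y)^{-1}$ is uniformly bounded, which proves (ii).

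(iii) On the closed positive chamber, $c(1+|H|)^{-n}e^{2\rho(H)}\leq J(H)\leq e^{2\rho(H)}$. The maximum of $\rho$ over unit vectors in this chamber is $|\rho|$. Hence $Z(t)\geq c_\delta e^{(2|\rho|-\delta)t}$ for every $\delta>0$. If $|H|=t$ and $|H_i|\leq\eta t$, then
\[
\rho(H)\leq t\big(\eta|\rho_i|+(|\rho|^2-|\rho_i|^2)^{1/2}\big).
\]
Since $\rho_i\neq0$, this is at most $(|\rho|-c)t$ when $\eta$ is small.
\end{proof}

The area $A(t)$ of the sphere of radius $t$ is a constant multiple of $t^{n-1}Z(t)$. Let $V(t)=\int_0^tA$ be the volume of the ball $B_t$. By (i), for each fixed $a>0$,
\begin{equation}\label{eq:vol}
V(t)\asymp\min(t,1)A(t),\qquad A(t+a\min(t,1))\leq C_aA(t),\qquad V(t/2)\leq Ce^{-ct}V(t).
\end{equation}

\subsection{Spherical functions and the spectral theorem}
Let $\Omega$ be the set of positive definite spherical functions on $G$. For $\varphi\in\Omega$ write $\varphi(\nu)=\int\varphi\,d\nu$, and define
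\[
\Delta_X\varphi=-E\varphi,\qquad \mu=\sqrt{1+E},\qquad \hat E=\min(E,1).
\]
We have $\varphi(g)=\langle\varrho(g)v,v\rangle$ for a unitary representation $\varrho$ and a smooth $K$-fixed unit vector $v$. Moreover $E=\sum\|d\varrho(Y)v\|^2$, where $Y$ runs over any orthonormal basis of $\mathfrak p$. Since $1-\operatorname{Re}\varphi(g)=\frac12\|\varrho(g)v-v\|^2$ and $\beta_r$ is symmetric, it follows that
\begin{equation}\label{eq:elem}
|\varphi|\leq1,\qquad|\partial_t\varphi(\exp t\omega)|\leq\sqrt E,\qquad0\leq1-\varphi(\beta_r)\leq\tfrac12r^2E .
\end{equation}

By the Bochner--Godement theorem, every $x\in L_2(\M)$ has a positive spectral measure $m_x$ on $\Omega$, of mass at most $\|x\|_2^2$, such that
\begin{equation}\label{eq:spectral}
\|\pi(\nu)x\|_2^2=\int_\Omega|\varphi(\nu)|^2\,dm_x(\varphi)
\end{equation}
for all bi-$K$-invariant $\nu$. If $Px=0$, applying this to the powers of $\beta_1$ gives $|\varphi(\beta_1)|\leq1-\theta$ for $m_x$-almost every $\varphi$. By \eqref{eq:elem}, $m_x$ is then carried by $\{E\geq\theta\}$. Consequently, when $\nu(G)=0$, we may assume $E\geq\theta$ in estimating \eqref{eq:spectral}.

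We need two classical bounds for simple $G$.
\begin{enumerate}[label=(S\arabic*)]
\item In real rank one, $E=|\rho|^2-z^2$ for some $z\in i\R\cup[0,|\rho|]$, and $|\varphi(\exp Y)|\leq C(1+|Y|)e^{-(|\rho|-\operatorname{Re}z)|Y|}$. This is Harish-Chandra's estimate \cite[Section 4.6]{GV88}.
\item In real rank at least two, $|\varphi(\exp Y)|\leq Ce^{-c|Y|}$ for all nonconstant $\varphi\in\Omega$. This is Cowling's quantitative property (T) \cite{Cow79,CHH88}.
\end{enumerate}

\begin{lem}\label{lem:mean}
For all $\varphi\in\Omega$ and $t>0$ we have $\int|\varphi|^2\,d\sigma_t\leq C(1+t)^2e^{-c\hat Et}$.
\end{lem}

\begin{proof}
In (S1) we have $|\rho|-\operatorname{Re}z\geq c\hat E$. So for simple $G$ of any rank, $|\varphi(\exp Y)|\leq C(1+|Y|)e^{-c\hat E|Y|}$. In general $\varphi$ is a product of positive definite spherical functions on the $G_i$, and one of them has eigenvalue at least $E/l$. Hence $|\varphi(\exp Y)|\leq C(1+|Y|)e^{-c\hat E\min_i|Y_i|}$. Now use Lemma~\ref{lem:geom}(iii).
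\end{proof}

\section{Maximal ergodic theorem for ball averages}\label{sec:ball}

We use the theorem of Yeadon and Junge--Xu \cite{Yea77}, \cite[Section 4]{JX07} in the following form. Let $(T_s)_{s\geq0}$ be a weak$^*$ continuous semigroup of normal, positive, unital, trace-preserving maps. Then the means $S^{-1}\int_0^ST_s\,ds$, $S>0$, are of weak type $1$ on $L_1$, and they map $L_p$ boundedly into $L_p(\ell_\infty)$ for $p>1$.

\begin{prop}\label{prop:ball}
For $1<p<\infty$ we have $\|\sup^+_{t>0}\pi(\beta_t)x\|_p\leq C_p\|x\|_p$. For each $R<\infty$, the family $(\pi(\beta_t))_{0<t\leq R}$ is of weak type $1$ on $L_1(\M)$.
\end{prop}

\begin{proof}
We may assume that $x$ is positive and $K$-invariant.

\emph{Bounded radii.} Let $h_s$ be the heat kernel of $X$. The maps $\pi(h_s)$ form a semigroup of the above kind on the $K$-fixed subalgebra. For $s\leq R^2$ we have $h_s\geq c_Rs^{-n/2}$ on $B_{2\sqrt s}$, by \cite{CY81}. Hence $\beta_t\leq C_Rt^{-2}\int_0^{t^2}h_s\,ds$ for $t\leq R$. This proves both assertions for $t\leq R$.

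\emph{Shells in a simple group.} Let $G$ be simple. For integers $k\geq0$, let $\gamma_k$ be the normalized volume on $B_{k+1}\setminus B_k$. We claim that $\|\sup_k^+\pi(\gamma_k)x\|_p\leq C_p\|x\|_p$.

In rank at least two, (S2) and \eqref{eq:spectral} give $\|\pi(\gamma_{k+1}-\gamma_k)\|_{2\to2}\leq Ce^{-ck}$. By interpolation these norms are summable on $L_p$ as well, and the claim follows by telescoping.

In rank one we compare shells with averages along a unipotent flow, an idea due to Bowen and Nevo \cite{BN15}. A root vector and its image under the Cartan involution generate a copy of $\mathfrak{sl}_2(\R)$, whose orbit through $o$ is a totally geodesic hyperbolic plane. So there are a one-parameter subgroup $(u_s)$ and $a>0$ with $\dist(o,u_so)=r$ for $s=2\sinh(r/a)$. Since $K$ is transitive on spheres, $m_K*\delta_{u_s}*m_K=\sigma_r$. With $S=2\sinh((k+1)/a)$ we obtain
\[
m_K*\Big(\frac1S\int_0^S\delta_{u_s}\,ds\Big)*m_K=\int_0^{k+1}\frac{\cosh(r/a)}{a\sinh((k+1)/a)}\,\sigma_r\,dr\geq c\int_k^{k+1}\sigma_r\,dr\geq c\gamma_k .
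\]
The claim follows from the maximal theorem for the flow $\pi(u_s)$ and the positivity of $\pi(m_K)$.

\emph{Large radii.} Apply the claim to $G_1,\dots,G_l$ in turn, each time to the majorant found at the previous step. This gives $a\geq0$ with $\|a\|_p\leq C_p\|x\|_p$ and $\pi(\gamma_{k_1}\otimes\dots\otimes\gamma_{k_l})x\leq a$ for all $k_1,\dots,k_l$. The products of shells partition $X$, and those which meet $B_t$ lie in $B_{t+\sqrt l}$. Hence, for $t\geq1$,
\[
\pi(\beta_t)x\leq\frac{V(t+\sqrt l)}{V(t)}\,a\leq Ca .\qedhere
\]
\end{proof}

\section{Spectral estimates for spherical averages}\label{sec:spec}

From now on $d=(n-1)/2$.

\begin{thm}\label{thm:decay}
There are $C,D,c_0>0$ such that, for all $\varphi\in\Omega$ and $t>0$,
\begin{equation}\label{eq:decay}
|\varphi(\sigma_t)|+\mu^{-1}|\partial_t\varphi(\sigma_t)|\leq C(1+t)^De^{-c_0\hat Et}(1+\mu t)^{-d}.
\end{equation}
\end{thm}

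\begin{proof}
Put $u(Y)=\varphi(\exp Y)$, so that $\varphi(\sigma_t)=Z(t)^{-1}\int_\Sp u(t\omega)J(t\omega)\,d\omega$. For $t\leq1/\mu$ the estimate follows from \eqref{eq:elem} and Lemma~\ref{lem:geom}(i). Fix $t\geq r_0:=1/\mu$.

\emph{Step 1: the equation.} On $K$-invariant functions in normal coordinates,
\[
\Delta_X=\Delta+\nabla\log J\cdot\nabla,
\]
where $\Delta$ and $\nabla$ are the Euclidean operators on $\mathfrak p$ \cite[Chapter II, \S3]{Hel84}. Indeed, both sides have radial part $\Delta_{\mathfrak a}+\sum m_\alpha(\coth\alpha)\,\partial_\alpha$. It follows that
\[
(\Delta+E)(J^{1/2}u)=U\,J^{1/2}u,\qquad U=\tfrac12\Delta\log J+\tfrac14|\nabla\log J|^2 .
\]
Define $w(r)\in C^\infty(\Sp)$ by $w(r)(\omega)=r^d(J^{1/2}u)(r\omega)$. In polar coordinates the equation becomes
\begin{equation}\label{eq:ode}
w''+\mu^2w=\mathcal L_rw,\qquad \mathcal L_r=r^{-2}\big(d(d-1)-\Delta_\Sp\big)+1+U(r\,\cdot).
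\end{equation}
Let $H^s$ denote the Sobolev spaces of $\Sp$. By Lemma~\ref{lem:geom}(ii), for each integer $k\geq0$,
\begin{equation}\label{eq:L}
\|\mathcal L_rf\|_{H^{-2k-2}}\leq C_k(1+r)^{C_k}r^{-2}\|f\|_{H^{-2k}} .
\end{equation}
Since $r_0\leq1$, \eqref{eq:elem} gives
\begin{equation}\label{eq:init}
\|w(r_0)\|_{H^0}+\mu^{-1}\|w'(r_0)\|_{H^0}\leq C\mu^{-d}.
\end{equation}

\emph{Step 2: iteration.} Put
\[
\Lambda^2=\sup_{0\leq r\leq t}Z(r)\int|\varphi|^2\,d\sigma_r\geq1,\qquad b_k=\max(d-k/2,0).
\]
We claim that for every $k\geq0$ and $r_0\leq r\leq t$,
\begin{equation}\label{eq:iter}
\|w(r)\|_{H^{-2k}}\leq C_k(1+t)^{C_k}\Lambda\,\mu^{-d}(\mu r)^{b_k},
\end{equation}
and that for $k\geq1$ the same bound holds for $\mu^{-1}w'(r)$. For $k=0$ this says $\|w(r)\|_{H^0}\leq C\Lambda r^d$, which holds by the definition of $\Lambda$. Assume \eqref{eq:iter} for some $k$. By \eqref{eq:ode},
\[
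w(r)=\cos(\mu(r-r_0))w(r_0)+\frac{\sin(\mu(r-r_0))}{\mu}w'(r_0)+\int_{r_0}^r\frac{\sin(\mu(r-s))}{\mu}\mathcal L_sw(s)\,ds .
\]
Using this formula, its derivative, \eqref{eq:L} and \eqref{eq:init}, we obtain
\[
\|w(r)\|_{H^{-2k-2}}+\mu^{-1}\|w'(r)\|_{H^{-2k-2}}\leq C\mu^{-d}+C(1+t)^C\Lambda\,\mu^{-d}\int_{r_0}^r(\mu s)^{b_k}\frac{ds}{\mu s^2}.
\]
The last integral equals
\[
\int_1^{\mu r}z^{b_k-2}\,dz\leq(\mu r)^{b_{k+1}}\int_1^\infty z^{-3/2}\,dz=2(\mu r)^{b_{k+1}} .
\]
This proves the claim. Since $b_{n-1}=0$, we conclude that
\begin{equation}\label{eq:w}
\|w(t)\|_{H^{-2(n-1)}}+\mu^{-1}\|w'(t)\|_{H^{-2(n-1)}}\leq C(1+t)^C\Lambda\,\mu^{-d}.
\end{equation}

\emph{Step 3: testing.} We have $\varphi(\sigma_t)=\int_\Sp w(t)a_t\,d\omega$, where
\[
a_t(\omega)=t^{-d}Z(t)^{-1}J(t\omega)^{1/2}.
\]
By Lemma~\ref{lem:geom}(ii), every derivative of $J^{1/2}$ is bounded by $J^{1/2}$ times a polynomial. Also $\|J(t\,\cdot)^{1/2}\|_{H^0}=Z(t)^{1/2}$, $0\leq Z'/Z\leq2|\rho|$ and $1/t\leq\mu$. Therefore
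\[
\|a_t\|_{H^{2(n-1)}}+\mu^{-1}\|\partial_ta_t\|_{H^{2(n-1)}}\leq C(1+t)^Ct^{-d}Z(t)^{-1/2}.
\]
Together with \eqref{eq:w}, this bounds the left side of \eqref{eq:decay} by
\[
C(1+t)^C(\mu t)^{-d}\Lambda Z(t)^{-1/2}.
\]
It remains to estimate $\Lambda$. For $r\leq t/2$ we use $|\varphi|\leq1$ and $Z(r)\leq Ce^{-ct}Z(t)$. For $t/2\leq r\leq t$ we use $Z(r)\leq Z(t)$ and Lemma~\ref{lem:mean}. This gives $\Lambda^2\leq C(1+t)^2e^{-c\hat Et}Z(t)$, and completes the proof.
\end{proof}

We have $\beta_t=V(t)^{-1}\int_0^t\sigma_sA(s)\,ds$. Integrate \eqref{eq:decay}, using \eqref{eq:vol} and $d\geq\frac12$. After decreasing $c_0$ we get
\begin{equation}\label{eq:balldecay}
|\varphi(\beta_t)|\leq C(1+t)^De^{-c_0\hat Et}\quad(t>0),\qquad|\varphi(\beta_r)|\leq C(r\mu)^{-1/2}\quad(0<r\leq1).
\end{equation}
The numbers $D$ and $c_0$ are now fixed.

\section{$L_2$-bounds associated to spherical averages}\label{sec:l2}

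\subsection{Decomposition of the averages}
Let $N\geq D+n$ be an integer, to be chosen in terms of $p$. Constants may now depend on $N$. For $0<r\leq1$ define
\[
q_r=(m_K-\beta_r*\beta_r)^{*N},\qquad\xi_r=m_K-q_r,\qquad\psi_r=q_r-q_{r/2}=\xi_{r/2}-\xi_r .
\]
The measures $q_r$ and $\psi_r$ have total mass zero and bounded total variation. Since $\pi(q_r)\to0$ strongly on $L_p(\M)$ as $r\to0$, for $p<\infty$,
\begin{equation}\label{eq:LP}
\pi(q_r)x=\sum_{j\geq0}\pi(\psi_{2^{-j}r})x .
\end{equation}

Let $\Iloc$ be the family of intervals $[2^{-m},2^{1-m}]$, $m\geq1$. Let $\mathcal I$ consist of these and the intervals $I_k=[k,k+1]$, $k\geq1$. For $I=[t_I,t_I+\ell]\in\mathcal I$ we write $\ell=\ell_I$ and put
\[
R_I=t_I+(2N+1)\ell,\qquad\Theta_I=(1+t_I)^{D-N}e^{-c_0\theta t_I/2},\qquad\Theta_k=\Theta_{I_k}.
\]
The exponential factor in \eqref{eq:decay} degenerates near the trivial representation. This is compensated by the factor $\hat E^N$ which the measures $q_r$ and $\psi_r$ will provide, because
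\begin{equation}\label{eq:Theta}
\hat E^N(1+t)^De^{-c_0\hat Et}\leq C\Theta_I\qquad(t\in I,\ E\geq\theta).
\end{equation}

\begin{lem}\label{lem:kernel}
Let $0<\epsilon\leq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $t\in I\in\mathcal I$ we have $|\sigma_t*\xi_{\epsilon\ell}|\leq C\epsilon^{-1}\beta_{R_I}$ as measures.
\item For $t,h>0$ we have $\|(\sigma_{t+h}-\sigma_t)*\xi_\epsilon\|\leq C\min(1,h/\epsilon)$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $\xi_r=\beta_r*\nu$, where $\|\nu\|\leq2^N$ and $\nu$ is supported in the closed ball of radius $(2N-1)r$.

(i) Put $r=\epsilon\ell$. Move the part of the sphere of radius $t$ lying in a ball $B(z,r)$ radially outward, by a distance in $[0,r]$. Its area does not decrease, by Lemma~\ref{lem:geom}(i), and it stays in $B(z,2r)$. So its area is at most $V(2r)/r$. The density of $\sigma_t*\beta_r$ at $z$ is therefore
\[
\frac{\sigma_t(B(z,r))}{V(r)}\leq\frac{V(2r)}{rV(r)A(t)}\leq\frac C{\epsilon\ell A(t)}\leq\frac C{\epsilon V(R_I)},
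\]
by \eqref{eq:vol}. Convolution with $\nu$ preserves this bound up to a constant, and the result is supported in the closed ball of radius $R_I$.

(ii) We may assume $h\leq\epsilon$. The measure $\sigma_t*\beta_\epsilon$ is the average of the normalized volumes of the balls $B(\exp(t\omega)o,\epsilon)$ against $Z(t)^{-1}J(t\omega)\,d\omega$. Replacing $t$ by $t+h$ changes this weight by $O(h)$ in $L_1(\Sp)$, by Lemma~\ref{lem:geom}(i). It changes each normalized ball by at most $2(V(\epsilon+h)-V(\epsilon))/V(\epsilon)\leq Ch/\epsilon$ in total variation.
\end{proof}

\subsection{The $L_2$-estimates}
Put $\zeta(z)=\min(z,1/z)^{1/2}$. Uniformly in $\epsilon$ and $\mu$,
\begin{equation}\label{eq:zeta}
\sum_{I\in\Iloc}\zeta(\epsilon\ell_I\mu)^2\leq C .
\end{equation}

\begin{lem}\label{lem:mult}
Let $0<\epsilon\leq1$, $I\in\mathcal I$, $h>0$ and $t,t+h\in I$. If $E\geq\theta$ and $z=\epsilon\ell\mu$, then
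\begin{align}
|\varphi(\psi_{\epsilon\ell})|&\leq C\zeta(z),\label{eq:m0}\\
|\varphi(\sigma_t*\psi_{\epsilon\ell})|&\leq C\epsilon^d\,\Theta_I\,\zeta(z),\label{eq:m1}\\
|\varphi((\sigma_{t+h}-\sigma_t)*\psi_{\epsilon\ell})|&\leq C\epsilon^d\,\Theta_I\,\zeta(z)\min\Big(1,\frac h{\epsilon\ell}\Big).\label{eq:m2}
\end{align}
\end{lem}

\begin{proof}
Put $r=\epsilon\ell$. We first show that
\begin{equation}\label{eq:psi}
|\varphi(\psi_r)|\leq C\hat E^N\min(z^{2N},z^{-1}).
\end{equation}
By \eqref{eq:elem}, $0\leq1-\varphi(\beta_r)^2\leq r^2E\leq\hat Ez^2$. This proves \eqref{eq:psi} for $z\leq2$. If $z>2$, then $\hat E=1$, and \eqref{eq:balldecay} gives
\[
|\varphi(\psi_r)|\leq N\big(\varphi(\beta_r)^2+\varphi(\beta_{r/2})^2\big)\leq C/z .
\]
Thus \eqref{eq:psi} holds, and it implies \eqref{eq:m0}.

Since $t\geq\ell$, we have $(1+\mu t)^{-d}\leq\epsilon^dz^{-d}$. Moreover
\[
\min(1,h\mu)\leq(1+z)\min(1,h/r),\qquad z^{-d}(1+z)\min(z^{2N},z^{-1})\leq2\zeta(z).
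\]
Now \eqref{eq:m1} and \eqref{eq:m2} follow from Theorem~\ref{thm:decay}, \eqref{eq:psi} and \eqref{eq:Theta}.
\end{proof}

\begin{prop}\label{prop:l2}
For $0<\epsilon\leq1$, $k\geq1$ and $x\in L_2(\M)$,
\begin{align*}
\Big\|\supn{t\in I_k}\pi(\sigma_t*\psi_\epsilon)x\Big\|_2&\leq C\epsilon^{(n-2)/2}\,\Theta_k\|x\|_2,\\
\Big\|\supn{I\in\Iloc,\,t\in I}\pi(\sigma_t*\psi_{\epsilon\ell_I})x\Big\|_2&\leq C\epsilon^{(n-2)/2}\|x\|_2 .
\end{align*}
If $n\geq3$, both estimates also hold with $q$ in place of $\psi$.
\end{prop}

\begin{proof}
We may assume $Px=0$. Consider $F(t)=\pi(\sigma_t*\psi_{\epsilon\ell})x$ on $I\in\mathcal I$. By \eqref{eq:spectral} and Lemma~\ref{lem:mult}, the numbers $s_j$ of Lemma~\ref{lem:chain} satisfy
\[
s_j\leq C2^{j/2}\min(1,2^{-j}/\epsilon)\,\epsilon^d\Theta_I\,\|\zeta(\epsilon\ell\mu)\|_{L_2(m_x)} .
\]
Hence $[F]_{2,I}\leq C\epsilon^{d-1/2}\Theta_I\|\zeta(\epsilon\ell\mu)\|_{L_2(m_x)}$. Lemma~\ref{lem:chain} gives the first estimate. The second follows on summing over $\Iloc$ by \eqref{eq:union} and \eqref{eq:zeta}. For $n\geq3$ the bounds can be summed in \eqref{eq:LP}.
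\end{proof}

\section{Local smoothing for actions of $SO^0(2,1)$}\label{sec:two}

When $n=2$, Proposition~\ref{prop:l2} gives no gain in $\epsilon$. In this case $X$ is the hyperbolic plane. Our theorems are unaffected by rescaling the metric, so we take the curvature to be $-1$. We use the following result of Hong, Lai and Wang \cite[Theorem 1.3]{HLW25}; see \cite[Theorem 1.2]{LL26b} for this form of the statement and a larger gain.

\begin{thm}[\cite{HLW25}]\label{thm:ls}
For $2<p<\infty$ there is $\delta>0$ with the following property. For $\chi\in C_c^\infty((\frac12,2))$, $j\geq1$ and $f\in L_p(\R^2;L_p(\M))$,
\[
\big\|e^{\pm is\sqrt{-\Delta}}\chi(2^{-j}\sqrt{-\Delta})f\big\|_{L_p(\R^2\times[1,2];L_p(\M))}\leq C_{p,\chi}2^{j(\frac12-\frac1p-\delta)}\|f\|_p .
\]
\end{thm}

We transfer this to actions, with an exponential loss in the radius which will turn out to be harmless.

\begin{prop}\label{prop:ls}
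Let $n=2$ and $2<p<\infty$. There is $\kappa\in(1/p,1)$ such that, for $I\in\mathcal I$, $0<h\leq\ell$ and $x\in L_p(\M)$,
\[
\Big(\frac1\ell\int_{I\cap(I-h)}\|\pi(\sigma_{t+h}-\sigma_t)x\|_p^p\,dt\Big)^{1/p}\leq Ce^{Ct_I}\Big(\frac h\ell\Big)^\kappa\|x\|_p .
\]
\end{prop}

\begin{proof}
Let $\mathcal Af(z,s)$ be the mean of $f$ over the Euclidean circle with center $z\in\mathbb C$ and radius $s$. Let $\|\cdot\|_{(R)}$ be the norm of $L_p(\mathbb C\times[R,8R],dz\,ds/R;L_p(\M))$. Put $\kappa=1/p+\delta$, decreasing $\delta$ so that $\kappa<1$.

The symbol of $\mathcal A(\cdot,s)$ is $\sum_\pm e^{\pm is|\xi|}a_\pm(s|\xi|)$ for $s|\xi|\geq\frac14$, where $a_\pm$ are symbols of order $-\frac12$. After a smooth cutoff to $|\xi|\sim2^j$, the factor $a_\pm(s|\xi|)$ has a kernel of $L_1$-norm $O(2^{-j/2})$, uniformly for $s\in[1,8]$. A derivative in $z$ or $s$ costs a factor $2^j$. Let $f=\sum_{j\geq0}f_j$ be an inhomogeneous Littlewood--Paley decomposition. Theorem~\ref{thm:ls} and its dilates give
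\[
\|\mathcal Af_j\|_{(1)}+2^{-j}\|\nabla_{z,s}\mathcal Af_j\|_{(1)}\leq C2^{-j\kappa}\|f\|_p ,
\]
the bound being trivial for bounded $j$. Put $\eta=h/\ell$, split the sum at $2^j\approx1/\eta$, and rescale. For every $R>0$ we obtain a decomposition $f=f'+f''$ with $\mathcal Af''$ smooth and
\begin{equation}\label{eq:split}
\|\mathcal Af'\|_{(R)}\leq C\eta^\kappa\|f\|_p,\qquad\|\nabla\mathcal Af''\|_{(R)}\leq CR^{-1}\eta^{\kappa-1}\|f\|_p .
\end{equation}

We may assume that $x$ is $K$-invariant. Realize $X$ as the upper half-plane and put $\Phi(go)=\pi(g)x$, so that $\|\Phi(z)\|_p=\|x\|_p$ for all $z$. The hyperbolic circle with center $a+ib$ and radius $t$ is the Euclidean circle with center and radius
\[
\Psi(a,b,t)=(a+ib\cosh t,\ b\sinh t).
\]
Its normalized hyperbolic length is $b/\operatorname{Im}z$ times its normalized Euclidean length. For $(a,b)\in[1,2]^2$ and $t\in I$, these circles lie in a rectangle of area at most $Ce^{2t_I}$ on which $\operatorname{Im}z\geq e^{-t_I-1}$. Let $f(z)=\Phi(z)/\operatorname{Im}z$ on this rectangle and $f=0$ elsewhere. Then $\|f\|_p\leq Ce^{Ct_I}\|x\|_p$, and
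\[
\pi(g)\pi(\sigma_t)x=b\,\mathcal Af(\Psi(a,b,t))\qquad\text{when }go=a+ib .
\]
Since $\pi(g)$ is an isometry, for each $(a,b)\in[1,2]^2$ we get
\[
\|\pi(\sigma_{t+h}-\sigma_t)x\|_p\leq2\|\mathcal Af(\Psi(a,b,t+h))-\mathcal Af(\Psi(a,b,t))\|_p .
\]

Take $R=\sinh t_I$, so that $\ell\leq R\leq C\ell e^{t_I}$. The map $\Psi$ is injective from $[1,2]^2\times I$ into $\mathbb C\times[R,8R]$. It has Jacobian $b\in[1,2]$, and $|\partial_t\Psi|\leq Ce^{t_I}$. Integrate the $p$-th power of the last inequality in $(a,b,t)$. Use the triangle inequality for $f'$ and the fundamental theorem of calculus for $f''$. By \eqref{eq:split}, the left side of the proposition is at most
\[
C(R/\ell)^{1/p}\big(\eta^\kappa+e^{t_I}hR^{-1}\eta^{\kappa-1}\big)\|f\|_p\leq Ce^{Ct_I}\eta^\kappa\|x\|_p .\qedhere
\]
\end{proof}

\section{Noncommutative ergodic theorems for semisimple Lie groups}\label{sec:main}

\subsection{The local part}

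\begin{prop}\label{prop:local}
For $p_n<p<\infty$ we have $\|\sup^+_{0<t\leq1}\pi(\sigma_t)x\|_p\leq C_p\|x\|_p$.
\end{prop}

\begin{proof}
For $t\in I\in\Iloc$ write $\sigma_t=\sigma_t*\xi_\ell+\sigma_t*q_\ell$. The first term is controlled by Lemma~\ref{lem:kernel}(i) and Proposition~\ref{prop:ball}. By \eqref{eq:LP} it suffices to show that
\[
S_\epsilon x=\big(\pi(\sigma_t*\psi_{\epsilon\ell_I})x\big)_{I\in\Iloc,\,t\in I}
\]
defines a map $L_p(\M)\to L_p(\M;\ell_\infty)$ of norm $O(\epsilon^\delta)$ for some $\delta>0$.

Let $n\geq3$. The norm of $S_\epsilon$ is $O(1)$ on $L_\infty$, and $O(\epsilon^{(n-2)/2})$ on $L_2$ by Proposition~\ref{prop:l2}. This settles $p\geq2$. On $L_r$ with $r>1$ the norm is $O(\epsilon^{-1})$, by Lemma~\ref{lem:kernel}(i) and Proposition~\ref{prop:ball}. For $p<2$, interpolation between $L_r$ and $L_2$ gives a power of $\epsilon$ which tends to $n/p'-1$ as $r\downarrow1$. This number is positive since $p>p_n$.

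Let $n=2$. Put $y_I=\pi(\psi_{\epsilon\ell_I})x$ and $F_I(t)=\pi(\sigma_t)y_I$, and let $a_I^p=\ell_I^{-1}\int_I\|F_I(t)\|_p^p\,dt$. Then
\[
\sum_{I\in\Iloc}a_I^p\leq C\epsilon\|x\|_p^p,\qquad\sum_{I\in\Iloc}\|y_I\|_p^p\leq C\|x\|_p^p .
\]
Indeed, for $p=2$ these follow from \eqref{eq:m1}, \eqref{eq:m0} and \eqref{eq:zeta}, and we interpolate with the trivial bounds on $L_\infty$. By Proposition~\ref{prop:ls}, the numbers $s_j$ attached to $F_I$ satisfy
\[
s_j\leq C2^{j/p}\min(a_I,2^{-j\kappa}\|y_I\|_p).
\]
Use the first bound when $2^{-j}\geq\epsilon^{1/2}$ and the second otherwise. This gives
\[
[F_I]_{p,I}\leq C\big(\epsilon^{-1/(2p)}a_I+\epsilon^{(\kappa-1/p)/2}\|y_I\|_p\big).
\]
By Lemma~\ref{lem:chain} and \eqref{eq:union}, the norm of $S_\epsilon$ is $O(\epsilon^{1/(2p)}+\epsilon^{(\kappa-1/p)/2})$.
\end{proof}

\subsection{The global part}
In the rest of this section, either $\nu_t=\sigma_t$ and $p_n<p<\infty$, or $\nu_t=\beta_t$ and $1<p<\infty$. Put $\vartheta=2\min(1/p,1/p')$, and fix $N\geq D+n$ with $(N-D)\vartheta/p'\geq4$.

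\begin{prop}\label{prop:global}
There is $c_1>0$ such that $F(t)=\pi(\nu_t*q_1)x$ satisfies
\[
[F]_{p,I_k}\leq Ck^{-2}e^{-c_1\theta k}\|x\|_p\qquad(k\geq1,\ x\in L_p(\M)).
\]
\end{prop}

\begin{proof}
Let $\|x\|_p=1$ and $t,t+h\in I_k$. Suppose first that $\nu_t=\sigma_t$. Interpolate the $L_2$-bounds \eqref{eq:m1} and \eqref{eq:m2} with the total variation bounds on $L_1$ or $L_\infty$, using Lemma~\ref{lem:kernel}(ii) for the difference. We get
\begin{align*}
\|\pi(\sigma_t*\psi_\epsilon)\|_{p\to p}&\leq C(\epsilon^d\Theta_k)^\vartheta,\\
\|\pi((\sigma_{t+h}-\sigma_t)*\psi_\epsilon)\|_{p\to p}&\leq C(\epsilon^d\Theta_k)^\vartheta\min(1,h/\epsilon).
\end{align*}
Sum over $\epsilon=2^{-j}$. For any $a\in(0,1)$ with $a\leq d\vartheta$,
\begin{equation}\label{eq:holder}
\|F(t)\|_p\leq C\Theta_k^\vartheta,\qquad\|F(t+h)-F(t)\|_p\leq C\Theta_k^\vartheta h^a .
\end{equation}

If $n\geq3$, then $d\vartheta=(n-1)\min(1/p,1/p')>1/p$, because $p>p_n$. So we may take $a>1/p$, and then $[F]_{p,I_k}\leq C\Theta_k^\vartheta$.

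If $n=2$, we take $a=d\vartheta=1/p$. Combining \eqref{eq:holder} with Proposition~\ref{prop:ls}, applied to $\pi(q_1)x$, gives
\[
s_j\leq C\min\big(\Theta_k^\vartheta,\ e^{Ck}2^{-j(\kappa-1/p)}\big).
\]
Since $\Theta_k\geq e^{-Ck}$, the second bound is the smaller one after $O(k)$ values of $j$, and it decays geometrically. Hence $[F]_{p,I_k}\leq Ck^2\Theta_k^\vartheta$.

Now let $\nu_t=\beta_t$. By \eqref{eq:elem} we have $|\varphi(q_1)|\leq\hat E^N$. So \eqref{eq:balldecay}, \eqref{eq:Theta} and interpolation give $\|F(t)\|_p\leq C\Theta_k^\vartheta$. Also $\|\beta_{t+h}-\beta_t\|\leq Ch$ by \eqref{eq:vol}. Thus $s_j\leq C2^{j/p}\min(\Theta_k^\vartheta,2^{-j})$, and $[F]_{p,I_k}\leq C\Theta_k^{\vartheta/p'}$.

In all three cases the assertion follows from the choice of $N$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:ball}]
Put $\varepsilon=c_1\theta\geq0$. By Proposition~\ref{prop:global} and Lemma~\ref{lem:chain}, every $y\in L_p(\M)$ satisfies
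\begin{equation}\label{eq:good}
\Big\|\supn{t\geq1}e^{\varepsilon t}\pi(\nu_t*q_1)y\Big\|_p\leq C\|y\|_p,\qquad e^{\varepsilon t}\pi(\nu_t*q_1)y\to0\quad\text{a.u.}
\end{equation}
For the second statement, apply Lemma~\ref{lem:chain} on $I_k$ with $\lambda=k^{-1/2}e^{-\varepsilon k}$. The resulting projections satisfy $\tau(e_k^\perp)\leq Ck^{-3p/2}\|y\|_p^p$, and we take $e=\bigwedge_{k\geq k_0}e_k$ with $k_0$ large. Using instead the same $\lambda$ on every $I_k$ shows that $(\pi(\nu_t*q_1))_{t\geq1}$ is of one-sided weak type $p$.

(i) For balls this is Proposition~\ref{prop:ball}. For spheres with $t\leq1$ it is Proposition~\ref{prop:local}. For $t\geq1$ write $\sigma_t=\sigma_t*\xi_1+\sigma_t*q_1$. Apply Lemma~\ref{lem:kernel}(i) and Proposition~\ref{prop:ball} to the first term, and \eqref{eq:good} to the second.

(ii) The maps $\pi(\nu_t)-P$ vanish on the range of $P$ and on $\ker\pi(m_K)$. By \eqref{eq:good} they tend to zero a.u.\ on the range of $\pi(q_1)=(1-T)^N\pi(m_K)$. These three subspaces span a dense subspace of $L_p(\M)$, by Subsection~\ref{sub:dyn}. So (i) and the Banach principle give b.a.u.\ convergence.

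Let $p>2$. By the operator Cauchy--Schwarz inequality and Lemma~\ref{lem:kernel}(i),
\[
|\pi(\beta_t)x|^2\leq\pi(\beta_t)(|x|^2),\qquad|\pi(\sigma_t*\xi_1)x|^2\leq C\pi(\beta_{R_{I_k}})(|x|^2)\quad(t\in I_k).
\]
By Proposition~\ref{prop:ball}, the right sides have a common majorant $a$ with $\|a\|_{p/2}\leq C\|x\|_p^2$. The projection $\chi_{[0,\lambda^2]}(a)$ shows that both families are of one-sided weak type $p$. Hence so is $(\pi(\nu_t)-P)_{t\geq1}$, and the Banach principle gives a.u.\ convergence.

(iii) Suppose $\theta>0$. Then $\|T^j-P\|_{2\to2}\leq(1-\theta)^{2j}$, while $\|T^j-P\|_{r\to r}\leq2$ for $1<r<\infty$. By interpolation $\|T^j-P\|_{p\to p}$ decays exponentially, so $1-T$ is invertible on $\ker P$. Thus $\pi(m_K)x-Px=\pi(q_1)y$ for some $y$ with $\|y\|_p\leq C_\theta\|x\|_p$. Then $\pi(\nu_t)x-Px=\pi(\nu_t*q_1)y$, and \eqref{eq:good} finishes the proof.
\end{proof}

\section{The critical exponent}\label{sec:end}

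In this section $p=p_n$ and $N\geq D+n$.

\begin{proof}[Proof of Theorem~\ref{thm:end}\textup{(i)}]
Ball averages of large radius need not be of weak type $1$. We avoid this difficulty by smoothing the spheres at a scale which grows with the radius.

For each $t>0$ choose $I\in\mathcal I$ containing $t$, and put $R(t)=R_I$. Define
\[
W_t=\beta_{R(t)}\quad\text{if }I\in\Iloc,\qquad W_t=\sum_{k\geq1}k^{-2}\beta_{R_{I_k}}\quad\text{otherwise}.
\]
The second measure is finite and independent of $t$. So $(\pi(W_t))_{t>0}$ is of weak type $1$ on $L_1(\M)$, by Proposition~\ref{prop:ball}.

Given $0<\epsilon\leq1$, put $r(t)=\epsilon\ell_I$ if $I\in\Iloc$, and $r(t)=\min(1,\epsilon k^2)$ if $I=I_k$. By Lemma~\ref{lem:kernel}(i),
\[
|\sigma_t*\xi_{r(t)}|\leq C\epsilon^{-1}W_t+C\beta_{R(t)} .
\]
By Proposition~\ref{prop:l2}, and since $\sum_kk^{n-2}\Theta_k\leq C$,
\[
\Big\|\supn{t>0}\pi(\sigma_t*q_{r(t)})y\Big\|_2\leq C\epsilon^{(n-2)/2}\|y\|_2 .
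\]
Thus for each positive $y\in L_1(\M)\cap L_2(\M)$ there is $b\geq0$ such that, for all $t>0$,
\begin{equation}\label{eq:bourgain}
\pi(\sigma_t)y\leq C\epsilon^{-1}\pi(W_t)y+C\pi(\beta_{R(t)})y+b,\qquad\|b\|_2\leq C\epsilon^{(n-2)/2}\|y\|_2 .
\end{equation}

It suffices to treat $x\geq0$, and by homogeneity to find $e$ with $\sup_t\|e(\pi(\sigma_t)x)e\|_\infty\leq C$ and $\tau(e^\perp)\leq C\|x\|_{p,1}^p$. For $i\geq0$ let
\[
e_i=\chi_{(2^i,2^{i+1}]}(x),\qquad x_i=xe_i,\qquad\tau_i=\tau(e_i),
\]
and discard the indices with $\tau_i=0$. Then $x\leq1+\sum_ix_i$, and
\[
L:=\sum_i2^i\tau_i^{1/p}\leq2\|x\|_{p,1}.
\]
Apply \eqref{eq:bourgain} to $x_i$ with $\epsilon_i=(\tau_i/L^p)^{1/n}\leq1$, and call the last term $b_i$. Put $y=\sum_i\epsilon_i^{-1}x_i$ and $b=\sum_ib_i$. Since $1/p=1-1/n$,
\begin{align*}
\|y\|_1&\leq2L^{p/n}\sum_i2^i\tau_i^{1-1/n}=2L^p,\\
\|b\|_2&\leq CL^{-\frac{p(n-2)}{2n}}\sum_i2^i\tau_i^{\frac{n-2}{2n}+\frac12}=CL^{p/2}.
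\end{align*}
Proposition~\ref{prop:ball} gives $a\geq0$ with $\pi(\beta_t)x\leq a$ for all $t$ and $\|a\|_p\leq C\|x\|_p\leq C\|x\|_{p,1}$. Summing over $i$, we find
\[
0\leq\pi(\sigma_t)x\leq1+C\pi(W_t)y+Ca+b\qquad(t>0).
\]
Choose a projection $e'$ with $\sup_t\|e'(\pi(W_t)y)e'\|_\infty\leq1$ and $\tau(e'^\perp)\leq C\|y\|_1$. Then $e=e'\wedge\chi_{[0,1]}(a)\wedge\chi_{[0,1]}(b)$ has the required properties, because
\[
\tau(e^\perp)\leq C\|y\|_1+\|a\|_p^p+\|b\|_2^2\leq C\|x\|_{p,1}^p .
\]

Finally, $L_{p,1}\cap L_2$ is dense in $L_{p,1}$, and Theorem~\ref{thm:main} applies to $L_2$ since $n\geq3$. As $P$ is bounded on $L_p$, the Banach principle gives b.a.u.\ convergence on $L_{p,1}(\M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:end}\textup{(ii)} and \textup{(iii)}]
Let $\bar G$ be the image of $G$ in the isometry group of $X$. It contains a torsion-free cocompact lattice $\Gamma$ \cite{Bor63}. The group $G$ acts transitively on the probability space $\Gamma\backslash\bar G$. For a function $f$ on the compact manifold $\Gamma\backslash X$, the value $\pi(\sigma_t)f(z)$ is the mean of the lift of $f$ over the sphere of radius $t$ about $z$.

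For (ii) we use Stein's example \cite{Ste76}. Fix $z_0\in\Gamma\backslash X$. Let $f(z)=s^{1-n}/\log(1/s)$ when $s=\dist(z,z_0)$ is small, and $f(z)=0$ otherwise. The decreasing rearrangement of $f$ is comparable to $u^{-1/p}/\log(1/u)$ near $u=0$. Hence $f\in L_{p,r}$ for all $r>1$.

The integral of $f$ over a smooth hypersurface through $z_0$ is infinite, because $\int_0ds/(s\log(1/s))=\infty$. For each $z\in X$ there are arbitrarily large spheres about $z$ which pass through a lift of $z_0$. Since $f$ is an increasing limit of continuous functions, its spherical means are lower semicontinuous in $t$. So $\limsup\pi(\sigma_t)f(z)=\infty$ for every $z$, even as $t\to\infty$ along the rationals.

For (iii), let $n=2$ and suppose that the inequality in (i) holds for this action. Let $f\in C_c(\R^2)$ be nonnegative. Transplant $f(\cdot/\delta)$ to a function $f_\delta$ on $\Gamma\backslash X$ by normal coordinates at $z_0$. As $\delta\to0$, the value of $\pi(\sigma_{\delta s})f_\delta$ at the point with coordinates $\delta z$ tends to the Euclidean mean $\mathcal Af(z,s)$, locally uniformly. Both sides of the weak type inequality scale by $\delta^2$. In the limit we get
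\[
\big|\{z\in\R^2:\sup_{s>0}\mathcal Af(z,s)>\lambda\}\big|\leq C\lambda^{-2}\|f\|_{2,1}^2 .
\]
This extends to indicators of open sets by monotone convergence, and then to indicators of Borel sets by outer regularity. Thus the Euclidean circular maximal operator would be of restricted weak type $(2,2)$, contrary to the theorem of Seeger, Tao and Wright \cite{STW03}.
\end{proof}

\begin{thebibliography}{MNS00}
\bibitem[Bor63]{Bor63} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.
\bibitem[Bou85]{Bou85} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I \textbf{301} (1985), 499--502.
\bibitem[Bou86]{Bou86} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. \textbf{47} (1986), 69--85.
\bibitem[BB19]{BB19} L. Bowen and P. Burton, \emph{Failure of the $L^1$ pointwise ergodic theorem for $\mathrm{PSL}_2(\R)$}, arXiv:1901.01299.
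\bibitem[BN15]{BN15} L. Bowen and A. Nevo, \emph{Hyperbolic geometry and pointwise ergodic theorems}, arXiv:1509.09218.
\bibitem[CY81]{CY81} J. Cheeger and S.-T. Yau, \emph{A lower bound for the heat kernel}, Comm. Pure Appl. Math. \textbf{34} (1981), 465--480.
\bibitem[Cow79]{Cow79} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979, 132--178.
\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.
\bibitem[CN01]{CN01} M. Cowling and A. Nevo, \emph{Uniform estimates for spherical functions on complex semisimple Lie groups}, Geom. Funct. Anal. \textbf{11} (2001), 900--932.
\bibitem[DP26]{DP26} S. Dakshi and S. Pusti, \emph{Spherical and lacunary maximal operators on rank one Riemannian symmetric spaces of noncompact type}, arXiv:2609.15514.
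\bibitem[GV88]{GV88} R. Gangolli and V. S. Varadarajan, \emph{Harmonic analysis of spherical functions on real reductive groups}, Springer, 1988.
\bibitem[Hel84]{Hel84} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem[Hon20]{Hon20} G. Hong, \emph{Noncommutative ergodic averages of balls and spheres over Euclidean spaces}, Ergodic Theory Dynam. Systems \textbf{40} (2020); arXiv:1701.04933.
\bibitem[HLW25]{HLW25} G. Hong, X. Lai and L. Wang, \emph{Noncommutative Bourgain's circular maximal theorem and a local smoothing estimate on the generalized Moyal planes}, arXiv:2501.08832.
\bibitem[HLW21]{HLW21} G. Hong, B. Liao and S. Wang, \emph{Noncommutative maximal ergodic inequalities associated with doubling conditions}, Duke Math. J. \textbf{170} (2021), 205--246.
\bibitem[HR25]{HR25} G. Hong and S. K. Ray, \emph{Noncommutative ergodic theorems for action of semisimple Lie groups}, arXiv:2508.07444.
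\bibitem[Ion00]{Ion00} A. D. Ionescu, \emph{Fourier integral operators on noncompact symmetric spaces of real rank one}, J. Funct. Anal. \textbf{174} (2000), 274--300.
\bibitem[JX07]{JX07} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. \textbf{20} (2007), 385--439.
\bibitem[LL26a]{LL26a} X. Lai and S. Liu, \emph{Noncommutative maximal averages over submanifolds and variable hypersurfaces}, arXiv:2609.34906.
\bibitem[LL26b]{LL26b} X. Lai and S. Liu, \emph{Two-dimensional local smoothing in noncommutative spaces and its applications}, arXiv:2611.30520.
\bibitem[MNS00]{MNS00} G. A. Margulis, A. Nevo and E. M. Stein, \emph{Analogs of Wiener's ergodic theorems for semisimple Lie groups II}, Duke Math. J. \textbf{103} (2000), 233--259.
\bibitem[MSS92]{MSS92} G. Mockenhaupt, A. Seeger and C. D. Sogge, \emph{Wave front sets, local smoothing and Bourgain's circular maximal theorem}, Ann. of Math. \textbf{136} (1992), 207--218.
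\bibitem[Nev94]{Nev94} A. Nevo, \emph{Pointwise ergodic theorems for radial averages on simple Lie groups I}, Duke Math. J. \textbf{76} (1994), 113--140.
\bibitem[Nev97]{Nev97} A. Nevo, \emph{Pointwise ergodic theorems for radial averages on simple Lie groups II}, Duke Math. J. \textbf{86} (1997), 239--259.
\bibitem[Nev06]{Nev06} A. Nevo, \emph{Pointwise ergodic theorems for actions of groups}, Handbook of Dynamical Systems, vol. 1B, Elsevier, 2006, 871--982.
\bibitem[NS97]{NS97} A. Nevo and E. M. Stein, \emph{Analogs of Wiener's ergodic theorems for semisimple groups I}, Ann. of Math. \textbf{145} (1997), 565--595.
\bibitem[STW03]{STW03} A. Seeger, T. Tao and J. Wright, \emph{Endpoint mapping properties of spherical maximal operators}, J. Inst. Math. Jussieu \textbf{2} (2003), 109--144.
\bibitem[Ste76]{Ste76} E. M. Stein, \emph{Maximal functions I: Spherical means}, Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.
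\bibitem[Yea77]{Yea77} F. J. Yeadon, \emph{Ergodic theorems for semifinite von Neumann algebras I}, J. London Math. Soc. \textbf{16} (1977), 326--332.
\end{thebibliography}

\end{document}
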